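\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{algo}{Algorithm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cO}{\mathcal O}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{The Iteration Complexity of Batched Second-Order Methods\\
Under Inexact Information}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, how many iterations are needed to
minimize a convex function on $\R^n$ with a $\gamma$-Lipschitz Hessian when
derivatives are inexact and every iteration may sample them at polynomially
many points. Let $R$ bound the distance to a minimizer and let $\epsilon$ be
the target accuracy. If the gradient and Hessian errors are small multiples of
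$\epsilon/R$ and $\sqrt{\gamma\epsilon/R}$, the answer is
$\min\{(\gamma R^3/\epsilon)^{2/7},\,n^{2/3}\}$. The lower bound holds for all
randomized methods. It shows that sampling cannot improve accelerated Newton
methods during their first $n^{2/3}$ iterations. The upper bound comes from a
method that learns its sampling covariance and reaches high accuracy in
$n^{2/3}$ iterations, with no dependence on $\gamma$ or on a condition number.
\end{abstract}

\noindent{\bf keywords} convex optimization, inexact Newton method, Hessian
approximation, parallel complexity, lower bounds.

\section{Introduction}

We study the problem
\begin{equation}\label{prob}
f_*=\min_{x\in\R^n}f(x),
\end{equation}
where $f$ is convex, has a minimizer $x_*$ with $\|x_*\|\le R$, and satisfies
\begin{equation}\label{class}
\|\nabla^2f(x)-\nabla^2f(x')\|\le\gamma\|x-x'\|,\qquad
\|\nabla f(x)\|\le G(1+\|x\|/R)^2\qquad\forall x,x'\in\R^n .
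\end{equation}
The second condition only names a constant, because it follows from the first
with $G=\|\nabla f(0)\|+R\|\nabla^2f(0)\|+\gamma R^2$. We take
$G\ge\max\{\gamma R^2,\epsilon/R\}$. A point $\bar x$ is an
$\epsilon$-solution if $f(\bar x)-f_*\le\epsilon$.

Ghadimi, Liu and Zhang \cite{GLZ} analyzed the cubic regularization of Newton's
method \cite{NP} with Hessians known up to an error $\mu$. Their accelerated
method takes $\cO(1)\{\sqrt{\mu R^2/\epsilon}+(\gamma R^3/\epsilon)^{1/3}\}$
iterations. The exponent $1/3$ has since been reduced to $2/7$ \cite{Chen}.
This is optimal when the dimension is large enough \cite{ASS,Aga}.

In these methods an iteration learns about $f$ near one point. Once derivatives
are obtained by sampling, there is no reason for this restriction. An iteration
can sample many points in parallel and build a model of $f$ on a large region.
The dimension then matters, and the basic question is how few iterations are
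possible for given $n$ and $\epsilon$. We answer it in the following model.

\begin{assumption}\label{oracle}
A call at $x\in\R^n$ returns a number $\hat f$, a vector $\hat g$ and a
symmetric matrix $\hat H$ with
\[
|\hat f-f(x)|\le\delta(R+\|x\|),\qquad\|\hat g-\nabla f(x)\|\le\delta,\qquad
\|\hat H-\nabla^2f(x)\|\le\mu .
\]
The errors are otherwise arbitrary and may change between iterations.
\end{assumption}

In one \emph{iteration} a method chooses at most $Q$ points and then receives
all the answers. Computation between iterations is not charged. Let $T(Q)$ be
the least number of iterations with which a randomized method finds an
$\epsilon$-solution with probability at least $2/3$, for every admissible $f$
and every admissible oracle.

\subsection{Our contribution}

We use the error levels $\delta=\tau\epsilon/R$ and
$\mu=\tau\sqrt{\gamma\epsilon/R}$ for a fixed small $\tau$. The relation
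$\mu\asymp\sqrt{\gamma\delta}$ is the usual one for sampled cubic
regularization \cite{Tri}. A gradient error much larger than $\epsilon/R$ makes
the problem unsolvable. Put $\Gamma=\gamma R^3/\epsilon$ and
$\ell=C_0\ln(2nGR/\epsilon)$, where $C_0$ is a large absolute constant.

\begin{theorem}\label{main}
Fix $\tau\in(0,10^{-3}]$ and let $\delta=\tau\epsilon/R$ and
$\mu=\tau\sqrt{\gamma\epsilon/R}$. There is $c_\tau>0$ such that, for every
$Q\ge1$,
\begin{equation}\label{lower}
T(Q)\ge c_\tau\,\frac{\min\{\Gamma^{2/7},\,n^{2/3}\}}{\ln(3nQ)}-1 .
\end{equation}
There is also $Q_0$, polynomial in $n$ and $GR/\epsilon$, such that
\begin{equation}\label{upper}
T(Q_0)\le\cO(1)\min\{\Gamma^{2/7}+\ell,\ n^{2/3}\ell^4\}.
\end{equation}
\end{theorem}

First, \eqref{lower} shows that the rate $\Gamma^{2/7}$ is optimal as soon as
$n\ge\Gamma^{3/7}$, up to logarithms, for any polynomial batch size. So $T$
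iterations can be forced in dimension about $T^{3/2}$. The recent parallel lower
bound for this class in \cite[Proposition 3.1]{Dorn} needs dimension about
$T^3$. Even for nonsmooth functions, the construction of \cite{BJLLS} needs
dimension about $T^2$. Those results allow exact oracles. Our proof uses the
oracle errors to pass their limits.

Second, \eqref{upper} shows that the dimension $T^{3/2}$ cannot be reduced. Past
that threshold a different method takes over, and the accuracy enters its
iteration count only through $\ell$. To our knowledge, the best earlier bound
with polylogarithmic dependence on $1/\epsilon$ for this class is the one for
cutting-plane methods, which is linear in $n$ \cite{NY}.

The term $\Gamma^{2/7}$ in \eqref{upper} is essentially known
\cite{BJLLS,Chen}. We give a short proof that covers Assumption~\ref{oracle}.
The new parts are the bound $n^{2/3}\ell^4$ and the matching lower bound.

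\subsection{Other related works}

The parallel oracle model is due to Nemirovski \cite{Nem}. Lower bounds for
highly smooth functions in high dimension, obtained by smoothing his function,
appear in \cite{AH,Garg,CGM}. Bubeck et al.\ \cite{BJLLS} shielded that function
by a \emph{wall}, which hides it from queries with a large unexplored component.
We use both ideas. Our wall is different: it is the distance to a simplex of
monotone sequences. It works because the monotone cone has logarithmic
statistical dimension \cite{ALMT}.

For $G$-Lipschitz convex functions, \cite{BJLLS} gives a method with about
$n^{1/3}(GR/\epsilon)^{2/3}$ iterations, and \cite{ReSQue,JST} reduce its work.
These methods smooth $f$ by a fixed Gaussian and reweight samples to model the
smoothed function on a ball. We borrow the reweighting but let the covariance
evolve. Our bound is smaller than theirs when $GR/\epsilon$ exceeds $\sqrt n$ by
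a polylogarithmic factor. Updating a Gaussian by smoothed Hessians is a known
device in bandit convex optimization \cite{LG}. Both of our methods use the
acceleration of Monteiro and Svaiter \cite{MS} with the damping of Carmon et
al.\ \cite{CHJJS}.

\subsection{Notation}

We write $\|\cdot\|$ for the Euclidean and spectral norms, $\|\cdot\|_F$ for the
Frobenius norm, and $\ip{\cdot}{\cdot}$ for the Euclidean and trace inner
products. The vector $\zeta$ is standard Gaussian, $\cO(1)$ is an absolute
constant, and $\delta_0=10^{-3}$. A subscript $+$ marks a variable after one
step.

From now on we replace $f(x)$ by $f(Rx)/\epsilon$. Thus
\[
R=\epsilon=1,\qquad\gamma=\Gamma,\qquad G\ge\max\{\gamma,1\},\qquad
\ell=C_0\ln(2nG).
\]
We choose $C_0$ so large that $\ell\ge400$.

\section{Accelerated inexact Newton method with damping}

This section proves the dimension-free part of \eqref{upper}. The method makes
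one call per iteration. We describe one phase, which halves the optimality gap.

\begin{algo}[One phase of the damped Newton method]\label{alg1}
The input is a point $x$ and a number $\Delta\ge\max\{1,f(x)-f_*\}$. Set $w=0$
and
\[
\alpha=\min\Big\{1,\Big(\frac\Delta{2\gamma}\Big)^{2/7},
\Big(\frac\Delta{4\mu}\Big)^{1/2}\Big\},\qquad r=\alpha^{3/2},\qquad
\lambda_0=\frac\Delta{\alpha^2}.
\]
\begin{enumerate}
\item Call the oracle at $y=(1-\alpha)x+\alpha w$. Take the least
$\lambda\ge\lambda_0$ for which $v=-(\hat H+\lambda I)^{-1}\hat g$ has norm at
most $r$. Put $\theta=\lambda_0/\lambda$.
\item Call the oracle at $z=y+v$, and let $g$ be the returned gradient.
\item Set $x_+=(1-\theta)x+\theta z$. Let $w_+$ be the projection of
$w-g/(\alpha\lambda)$ onto the unit ball.
\item Repeat until the sum $\Theta$ of the numbers $\theta\alpha$ reaches $6$.
Output the average of the points $x$ used in step 1, with weights
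$\theta\alpha/\Theta$.
\end{enumerate}
\end{algo}

\begin{theorem}\label{thm1}
Let $\delta\le\delta_0$. Algorithm~\ref{alg1} outputs a point with gap at most
$\Delta/2$ after at most $30/\alpha$ calls. Running it from $x=0$ with
$\Delta=G,G/2,\dots$ gives a $1$-solution after
$\cO(1)\{\gamma^{2/7}+\sqrt\mu+\ln(2G)\}$ calls.
\end{theorem}

\begin{proof}
The choice of $\alpha$ gives $\mu+\gamma r/2\le\lambda_0/2$. So step 1 is well
defined, and $\|v\|=r$ whenever $\theta<1$. Taylor's formula gives
\begin{equation}\label{ms}
\|g+\lambda v\|\le2\delta+\lambda\|v\|/2 .
\end{equation}
By convexity, and since $\|v+\alpha(w-x_*)\|\le3\alpha$,
\[
f(z)\le(1-\alpha)f(x)+\alpha f_*+\ip g{v+\alpha(w-x_*)}+3\alpha\delta .
\]
Since the projection is nonexpansive,
\[
\tfrac\Delta2\|w_+-x_*\|^2\le\tfrac\Delta2\|w-x_*\|^2-\theta\alpha\ip g{w-x_*}
+\tfrac\theta{2\lambda}\|g\|^2 .
\]
Let $P=f(x)-f_*+\frac\Delta2\|w-x_*\|^2$. The last two inequalities and
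\eqref{ms} imply
\begin{align*}
P_+&\le P-\theta\alpha(f(x)-f_*-3\delta)
+\tfrac\theta{2\lambda}\big(\|g+\lambda v\|^2-\lambda^2\|v\|^2\big)\\
&\le P-\theta\alpha(f(x)-f_*-4\delta)-\lambda_0\|v\|^2/4,
\end{align*}
where we used $4\delta^2/\lambda\le\alpha\delta$. Initially $P\le3\Delta/2$, and
always $\Theta\le7$. Summing over the steps gives
\[
\sum\theta\alpha(f(x)-f_*)+\sum\lambda_0\|v\|^2/4\le3\Delta/2+4\delta\Theta
\le2\Delta .
\]
A step with $\theta<1$ contributes $\alpha\Delta/4$ to the second sum, so there
are at most $8/\alpha$ such steps. At most $7/\alpha$ steps have $\theta=1$. The
output has gap at most $\Delta/4+4\delta\le\Delta/2$. For the last claim, note
that $f(0)-f_*\le G$ and sum $30/\alpha$ over the phases with $\Delta>1$.
\end{proof}

\section{Accelerated inexact method with a learned covariance}

In this section the iterate is a Gaussian distribution. For $x\in\R^n$ and
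$A\in\R^{n\times n}$ define
\[
F(x,A)=\E f(x+A\zeta).
\]
This function is jointly convex, and $F(x,A)\ge f(x)$. For a pair $(z,Z)$ we
write
\begin{equation}\label{gH}
g=\E\nabla f(z+Z\zeta),\quad H=\E\nabla^2f(z+Z\zeta)\succeq0,\quad
\nu=\operatorname{tr}(Z^\top HZ),\quad S=\ip g{z-x_*}+\nu .
\end{equation}
Gaussian integration by parts shows that the gradient of $F$ at $(z,Z)$ is
$(g,HZ)$. Comparing with $F(x_*,0)=f_*$ gives
\begin{equation}\label{Sgap}
0\le F(z,Z)-f_*\le S .
\end{equation}

A gradient step in $Z$ shrinks the Gaussian along the directions in which $H$ is
large. The danger is that $x_*$ then lies much farther away in the norm defined
by the new covariance. The next lemma controls this effect by $S$, which is also
the quantity that measures the progress of a step.

\begin{lemma}\label{key}
If $\|z\|\le10$ and $\|Z\|_F\le2$, then
$\|Z^\top H(z-x_*)\|\le\ell(2S+\nu)+1$.
\end{lemma}

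\begin{proof}
Let $X=z+Z\zeta$ and
\[
q_1=\ip{\nabla f(X)}{X-x_*},\qquad q_2=\ip{\nabla f(X)}{X-z}+f(z)-f_* .
\]
By convexity, both variables are at least $f(X)-f_*\ge0$. Their means are
$\E q_1=S$ and $\E q_2=\nu+f(z)-f_*\le\nu+S$. By \eqref{class},
$\E q_i^2\le\cO(1)G^2$. The difference $q_1-q_2$ equals
$\ip{\nabla f(X)}{z-x_*}$ plus a constant. Integration by parts therefore gives
\[
Z^\top H(z-x_*)=\E[\zeta(q_1-q_2)] .
\]
Let $\xi$ be the component of $\zeta$ along any unit vector. Splitting at
$|\xi|=\ell$ and using the Cauchy--Schwarz inequality, we get
\[
|\E[\xi q_i]|\le\ell\,\E q_i+\cO(1)Ge^{-\ell^2/8}\le\ell\,\E q_i+\tfrac12 .
\]
Adding the bounds for $i=1,2$ proves the lemma.
\end{proof}

We fix the parameters
\begin{equation}\label{par}
\alpha=n^{-2/3}\ell^{-3},\qquad L=\alpha^{-3/2}=n\ell^{9/2},\qquad
\rho=\alpha\ell\sqrt n=n^{-1/6}\ell^{-2}.
\end{equation}
For $u\in\R^n$ and any $E\in\R^{n\times n}$, put
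$|(u,E)|=(\|u\|^2+\|E\|_F^2/\rho^2)^{1/2}$. Let $\mathcal D$ be the unit ball of
this norm.

\begin{algo}[The covariance learning method]\label{alg2}
Start with $x=w=0$, $A=I/L$ and $\Delta=4G$. While $\Delta>1/2$, do the
following.
\begin{enumerate}
\item Put $\lambda=\alpha\Delta$, $\eta=\rho^2/\lambda$ and
$y=(x+\alpha w)/(1+\alpha)$. To each $(u,E)\in\mathcal D$ associate
\[
z=y+\frac{Au}{1+\alpha},\qquad Z=A(I-E).
\]
From one batch of calls, build estimates $\tilde g(u,E)$ and $\tilde J(u,E)$ of
the quantities $g$ and $HZ$ at $(z,Z)$.
\item Let $\Omega(u,E)=(-A^\top\tilde g/\lambda,\ \eta A^\top\tilde J)$. Find
$(u,E)\in\mathcal D$ such that
\begin{equation}\label{fix}
(u,E)=\theta\,\Omega(u,E),\qquad\text{where }\theta=1/\max\{1,|\Omega(u,E)|\}.
\end{equation}
\item With $w'=w+Au/\alpha$, set
\[
x_+=(1-\theta)x+\theta z,\qquad A_+=A(I-\theta E),\qquad
w_+=x_++A_+A^{-1}(w'-x_+).
\]
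\item If $\theta=1$, set $\Delta_+=\Delta/(1+\alpha/4)$. Otherwise keep
$\Delta$.
\end{enumerate}
Output $x$.
\end{algo}

We need the following property of the estimates. Section~\ref{impl} shows how to
obtain it by sampling.

\begin{assumption}\label{model}
The maps $\tilde g$ and $\tilde J$ are continuous on $\mathcal D$. If
$\|y\|\le10$ and $\|A\|_F\le1$, then $\|\tilde g-g\|\le3\delta_0$ and
$\|\tilde J-HZ\|_F\le3\delta_0$ throughout $\mathcal D$.
\end{assumption}

Equation \eqref{fix} has a solution by Brouwer's theorem. We call a step
\emph{full} if $\theta=1$ and \emph{damped} otherwise. In a damped step
$|(u,E)|=1$. The analysis follows the quantities
\[
a=A^{-1}(x-x_*),\qquad b=A^{-1}(w-x_*),\qquad
P=\frac{F(x,A)-f_*}\Delta+\frac{\|b\|^2}{2L^2},
\]
and maintains the bounds
\begin{equation}\label{inv}
\|a\|\le4L,\qquad\|b\|\le2L,\qquad\|A\|\le2/L .
\end{equation}

\begin{lemma}\label{step}
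Suppose that Assumption~\ref{model} holds, and that \eqref{inv} holds at the
start of a step. Let $s=\theta\alpha S/\Delta\ge0$, where $S$ is evaluated at
the solution of \eqref{fix}. Then
\begin{align}
P_+&\le P-\frac\alpha2|(u,E)|^2-\frac s2+\frac{98\alpha}{\ell^2}
+\frac{24\alpha\delta_0}\Delta,\label{recP}\\
\|a_+\|&\le\max\{\|a\|,3L\}+L\Big(\frac s{16}+\frac{24\alpha}{\ell^2}\Big),
\label{reca}\\
\|A_+\|&\le(1+\alpha/\ell^2)\|A\| .\label{recA}
\end{align}
\end{lemma}

\begin{proof}
Put $b'=A^{-1}(w'-x_*)=b+u/\alpha$ and $a_z=A^{-1}(z-x_*)$. Since
$z=(x+\alpha w')/(1+\alpha)$, we have
\begin{equation}\label{geom}
z-x=\alpha(w'-z),\qquad a_z=\frac{a+\alpha b'}{1+\alpha},\qquad
\|b'\|\le3L,\qquad\|a_z\|\le4L .
\end{equation}
Also $\|y\|,\|z\|\le9$, $\|A\|_F\le1$ and $\|Z\|_F\le2$. So
Assumption~\ref{model} and Lemma~\ref{key} apply.

Let $p=A^\top g$, $M=A^\top HZ$ and $e=6\delta_0/L$. Equation \eqref{fix} gives
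\begin{equation}\label{opt}
\|\theta p+\lambda u\|\le e,\qquad\|\theta M-E/\eta\|_F\le e .
\end{equation}
Because $\eta=\alpha n\ell^2/\Delta$ and $\Delta>1/2$, we have
$\eta e\le\alpha/\ell^2\le\rho$. From $\nu=\ip M{I-E}$ we get
\begin{equation}\label{trace}
\theta\nu\le2\sqrt n\,(\|E\|_F/\eta+e).
\end{equation}

\emph{Descent in the old metric.} The pair $(x_+,A_+)$ equals
$(1-\theta)(x,A)+\theta(z,Z)$. Convexity and \eqref{geom} give
\begin{align*}
F(x_+,A_+)-F(x,A)&\le\theta\big[\ip g{z-x}+\ip{HZ}{Z-A}\big]\\
&=\theta\alpha\ip p{b'}-\theta\alpha S+\theta\alpha\nu-\theta\ip ME .
\end{align*}
We bound the terms by \eqref{opt} and \eqref{trace}, using $u=\alpha(b'-b)$ and
$\alpha^2\lambda=\Delta/L^2$:
\begin{align*}
\theta\alpha\ip p{b'}&\le\frac\Delta{2L^2}\big(\|b\|^2-\|b'\|^2\big)
-\frac\lambda2\|u\|^2+3\alpha Le,\\
-\theta\ip ME&\le-\frac{\|E\|_F^2}\eta+\rho e,\\
\theta\alpha\nu&\le\frac{\|E\|_F^2}{2\eta}+\frac{2\alpha^2n}\eta
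+2\alpha\sqrt n\,e .
\end{align*}
The terms containing $e$ sum to at most $4\alpha Le=24\alpha\delta_0$. Also
$2\alpha^2n/\eta=2\alpha\Delta/\ell^2$ and $1/\eta=\lambda/\rho^2$. Dividing by
$\Delta$, we obtain
\begin{equation}\label{old}
\frac{F(x_+,A_+)-f_*}\Delta+\frac{\|b'\|^2}{2L^2}\le
P-\frac\alpha2|(u,E)|^2-s+\frac{2\alpha}{\ell^2}
+\frac{24\alpha\delta_0}\Delta .
\end{equation}

\emph{Change of metric.} Let $a'=A^{-1}(x_+-x_*)=(1-\theta)a+\theta a_z$. This
is a convex combination of $a$ and $b'$. Step 3 gives
\[
a_+=a'+d,\qquad b_+=b'+d,\qquad\text{where }d=\theta(I-\theta E)^{-1}Ea' .
\]
We have $\|E\|\le\rho\le1/100$, so $\|d\|\le L$. To improve this, note that
$\|a'-a_z\|\le7\alpha L$ by \eqref{geom}. Let $c=(I-E)^{-1}a_z$, so that
$\|c\|\le5L$ and $Zc=z-x_*$. Then
\[
Ea_z=(I-E)Ec,\qquad\|Ec-\theta\eta Mc\|\le5\eta eL,\qquad
Mc=(I-E)^{-\top}Z^\top H(z-x_*).
\]
Since $5eL\le1$, Lemma~\ref{key} yields
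\[
\|d\|\le2\theta\eta\ell(2S+\nu)+4\eta+8\rho\alpha L .
\]
Here $4\theta\eta\ell S=4n\ell^3s$ and $4\eta\le8\alpha n\ell^2$. By
\eqref{trace}, $2\theta\eta\ell\nu\le8\ell\rho\sqrt n=8\alpha n\ell^2$. With
\eqref{par} we conclude that
\begin{equation}\label{drift}
\frac{\|d\|}L\le\frac{4s}{\ell^{3/2}}+\frac{16\alpha}{\ell^{5/2}}
+\frac{8\alpha}{\ell^2}\le\frac s{16}+\frac{24\alpha}{\ell^2}.
\end{equation}
This proves \eqref{reca}.

Replacing $b'$ by $b_+$ raises the left side of \eqref{old} by at most
$4\|d\|/L\le s/4+96\alpha/\ell^2$. Replacing $\Delta$ by $\Delta_+$ matters only
in a full step. In that case $(x_+,A_+)=(z,Z)$, and by \eqref{Sgap} the increase
is at most $\alpha S/(4\Delta)=s/4$. This proves \eqref{recP}.

\emph{Size of $A$.} Let $B=A^\top HA\succeq0$, so that $M=B(I-E)$. By
\eqref{opt},
\[
(I+\theta\eta B)(I-E)=I-(E-\theta\eta M)
\]
has norm at most $1+\eta e$. Hence $\|I-E\|\le1+\alpha/\ell^2$. The same bound
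holds for $I-\theta E=(1-\theta)I+\theta(I-E)$, which gives \eqref{recA}.
\end{proof}

\begin{theorem}\label{thm2}
Under Assumption~\ref{model}, Algorithm~\ref{alg2} stops after at most
$2n^{2/3}\ell^4$ steps and outputs a $1$-solution.
\end{theorem}

\begin{proof}
Initially \eqref{inv} holds with $\|a\|,\|b\|\le L$. Moreover,
$F(0,I/L)-f_*\le G\,\E(1+\|\zeta\|/L)^3\le2G$, so $P\le1$.

Suppose that \eqref{inv} held at the start of each of the first $k$ steps. At
most $\ell/\alpha$ of these steps are full, because each full step divides
$\Delta$ by $1+\alpha/4$. For the same reason, the sum of $\alpha/\Delta$ over
the full steps is at most $10$. So the two positive terms in \eqref{recP} sum
over the full steps to at most $98/\ell+240\delta_0\le1/2$. In a damped step
they are at most $\alpha/4$ in total, while $|(u,E)|=1$.

Let $k'$ be the number of damped steps. After step $k$ we therefore have
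\[
P+\frac12\sum s+\frac{\alpha k'}4\le\frac32 .
\]
It follows that $\|b\|\le2L$, $\sum s\le3$, $k'\le6/\alpha$ and
$k\le2\ell/\alpha$. Then \eqref{reca} and \eqref{recA} give
\[
\|a\|\le3L+L\Big(\frac3{16}+\frac{48}\ell\Big)\le4L,\qquad
\|A\|\le\frac{e^{2/\ell}}L\le\frac2L .
\]
So \eqref{inv} holds after step $k$, and by induction it always holds. The
method stops within $2\ell/\alpha=2n^{2/3}\ell^4$ steps. At that point
$f(x)-f_*\le F(x,A)-f_*\le P\Delta\le3/4$.
\end{proof}

Neither the method nor the bound involves $\gamma$. The exponent can be read
from the proof. In the metric of the current covariance, the minimizer stays
within distance $4L$, and $L$ is $n$ up to logarithms. One batch models $F$ on a
ball of radius one. Acceleration crosses this distance in about $L^{2/3}$
steps.

\section{Implementation issues}\label{impl}

We now obtain Assumption~\ref{model} from one batch of inexact gradients. Fix
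$y$ and $A$. For $\|\bar u\|\le1$ and $\|E\|_F\le1/100$, put $z=y+A\bar u$,
$Z=A(I-E)$ and
\[
\xi=(I-E)^{-1}(\zeta-\bar u),\qquad
\omega=\frac{\exp\big((\|\zeta\|^2-\|\xi\|^2)/2\big)}{|\det(I-E)|},\qquad
\bar\omega=\min\{\omega,B\}\,\mathbf 1_{\{\|\zeta\|\le B\}},
\]
where $B\ge1$ is a truncation level. Draw independent copies
$\zeta_1,\dots,\zeta_Q$ of $\zeta$. Let $\hat g_i$ be the gradient returned at
$y+A\zeta_i$, and define
\[
\tilde g=\frac1Q\sum_{i=1}^Q\bar\omega_i\hat g_i,\qquad
\tilde J=\frac1Q\sum_{i=1}^Q\bar\omega_i\hat g_i\xi_i^\top .
\]
These maps are continuous in $(\bar u,E)$.

\begin{lemma}\label{sample}
Let $\delta\le\delta_0$, $\|y\|\le10$, $\|A\|_F\le1$ and $\beta\in(0,1/2)$. There
are $B=\mathrm{poly}(n,G)$ and $Q=\mathrm{poly}(n,G)\ln(1/\beta)$ such that,
with probability at least $1-\beta$,
\[
\|\tilde g-g\|\le3\delta_0,\qquad\|\tilde J-HZ\|_F\le3\delta_0
\]
for all $\|\bar u\|\le1$ and $\|E\|_F\le1/100$.
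\end{lemma}

\begin{proof}
The weight $\omega$ is the density of $N(\bar u,(I-E)(I-E)^\top)$ with respect to
$N(0,I)$, and $y+A\zeta=z+Z\xi$. Hence
\[
\E\omega=1,\quad\E[\omega\xi\xi^\top]=I,\quad
\E[\omega\nabla f(y+A\zeta)]=g,\quad
\E[\omega\nabla f(y+A\zeta)\xi^\top]=HZ .
\]
Let $1+e_j$ be the eigenvalues of $(I-E)(I-E)^\top$. Then
$\sum_je_j^2\le10^{-3}$. In the eigenbasis, a Gaussian integral gives
\[
\E\omega^4=\prod_j(1+e_j)^{-3/2}(1-3e_j)^{-1/2}
\exp\Big(\frac{6\bar u_j^2}{1-3e_j}\Big)\le\cO(1),
\]
because the terms linear in $e_j$ cancel in the logarithm of the first two
factors.

Let $\phi$ be any scalar entry of $1$, $\xi\xi^\top$, $\nabla f(y+A\zeta)$ or
$\nabla f(y+A\zeta)\xi^\top$. Then $|\phi|\le\cO(1)G(1+\|\zeta\|)^3$. Also
$0\le\omega-\bar\omega\le(\omega^2+\omega\|\zeta\|)/B$. The Cauchy--Schwarz
inequality gives $|\E[(\omega-\bar\omega)\phi]|\le\cO(1)Gn^2/B$. We choose
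$B=\cO(1)Gn^3$ so that this is at most $\delta_0/(2n)$.

On $\{\|\zeta\|\le B\}$, the functions $\ln\omega$ and $\phi$ are Lipschitz in
$(\bar u,E)$ with constants polynomial in $n$ and $G$. The map
$t\mapsto\min\{e^t,B\}$ is $B$-Lipschitz. So $\bar\omega\phi$ is bounded and
Lipschitz in $(\bar u,E)$, again with polynomial constants. Apply Hoeffding's
inequality on a net of the parameter set, which has dimension $n+n^2$. For $Q$
as stated, with probability at least $1-\beta$, every sample mean of
$\bar\omega\phi$ is within $\delta_0/n$ of $\E[\omega\phi]$, uniformly in
$(\bar u,E)$.

On this event, exact gradients would give errors at most $\delta_0$. Moreover,
$Q^{-1}\sum_i\bar\omega_i\le2$ and
$Q^{-1}\sum_i\bar\omega_i\xi_i\xi_i^\top\preceq2I$. The oracle errors thus change
$\tilde g$ by at most $2\delta$. For any matrix $U$ with $\|U\|_F=1$, they change
$\ip{\tilde J}U$ by at most
\[
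\frac\delta Q\sum_i\bar\omega_i\|U\xi_i\|\le
\delta\Big(\frac1Q\sum_i\bar\omega_i\Big)^{1/2}
\Big(\frac1Q\sum_i\bar\omega_i\|U\xi_i\|^2\Big)^{1/2}\le2\delta .
\]
These bounds hold however the errors depend on the samples.
\end{proof}

Use fresh samples in every step, with $\bar u=u/(1+\alpha)$ and
$\beta=\alpha/(20\ell)$. Stop after at most $2\ell/\alpha$ steps. By a union
bound, Theorem~\ref{thm2} applies with probability at least $0.9$.

Algorithm~\ref{alg2} needs no values and no Hessians from the oracle, since
$\tilde J$ estimates the smoothed Hessian from gradients. Solving \eqref{fix}
requires no further calls. We make no claim about its arithmetic cost.

\section{Lower complexity bound}

The next theorem allows general error levels. Put $\Lambda=4\sqrt{\ln(3nQ)}$.

\begin{theorem}\label{thm3}
Let $\delta\le1$, and let $m\ge1$ be an integer such that
\begin{gather}
\delta\ge2800\sqrt{1+\ln m}\,
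\max\Big\{\frac{\Lambda^2m^{3/2}}n,\ \frac1{\sqrt m}\Big\},\label{cond1}\\
\gamma\ge48\cdot700^2\Lambda^2m^{7/2},\qquad
\mu\ge700\Lambda m^{3/2}\delta .\label{cond2}
\end{gather}
For every randomized method that uses fewer than $m$ iterations of $Q$ calls,
there are an admissible function and an admissible oracle on which it finds a
$1$-solution with probability at most $1/20$.
\end{theorem}

The hard function depends only on the first
$n'=\min\{n,\lceil\Lambda^2m^2\rceil\}$ coordinates, so we work in $\R^{n'}$. Set
\[
\kappa=\frac\Lambda{\sqrt{n'}},\qquad\kappa'=\kappa\sqrt{1+\ln m},\qquad
K=700\kappa m^{3/2},\qquad
\sigma=\frac1{K\sqrt{n'}}=\frac1{700\Lambda m^{3/2}} .
\]
The definition of $n'$ and \eqref{cond1} give
\begin{equation}\label{facts}
K\ge400\sqrt m,\qquad\frac K{\sqrt{n'}}\le K\kappa'\le\frac\delta4,\qquad
\kappa'\le\frac12,\qquad n'\ge\max\{2m,1/\sigma\}.
\end{equation}

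Let $v_1,\dots,v_m$ be orthonormal. Put $p_0=0$ and
$p_j=(v_1+\dots+v_j)/(2\sqrt m)$, and let
\[
C_j=\operatorname{conv}\{p_0,\dots,p_j\}
=\Big\{\sum_{i\le j}c_iv_i:\ \frac1{2\sqrt m}\ge c_1\ge\dots\ge c_j\ge0\Big\}.
\]
Write $\Pi_j$ for the projection onto $C_j$ and $d_j$ for the distance to $C_j$.
The chain and the wall are
\[
\varphi_i(x)=16-32\sqrt m\,\ip{v_i}x-\frac{8i}m,\qquad
N_j=\max_{1\le i\le j}\varphi_i,\qquad W_j=\sqrt{1+K^2d_j^2}.
\]
We join them by a smooth maximum $\psi(s,t)=t+\chi(s-t)$. Here $\chi(t)$ equals
$0$ for $t\le-1$, equals $(t+1)^2/4$ for $|t|\le1$, and equals $t$ for $t\ge1$.
The function $\psi$ is convex and nondecreasing in both arguments, and
$0\le\psi(s,t)-\max\{s,t\}\le1/4$. It depends on $s$ only through
$\max\{s,t-1\}$. For $0\le j<m$ define
\[
h=\psi(N_m,W_m),\qquad h_j=\psi(N_{j+1},W_j),\qquad
f(x)=\E h(x+\sigma\zeta),\qquad f_j(x)=\E h_j(x+\sigma\zeta).
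\]
Note that $f_j$ depends only on $v_1,\dots,v_{j+1}$.

We have $\nabla W_j(x)=\Psi(x-\Pi_jx)$, where
$\Psi(t)=K^2t/\sqrt{1+K^2\|t\|^2}$. The map $\Psi$ is bounded by $K$, and its
Jacobian has norm at most $\min\{K^2,K/\|t\|\}$. Almost everywhere,
\begin{equation}\label{gradh}
\nabla h=(1-\chi')\nabla W_m+\chi'\nabla N_m,\qquad\chi'=\chi'(N_m-W_m)\in[0,1].
\end{equation}
The same formula holds for $h_j$. In particular, $h$ and $h_j$ are convex and
$K$-Lipschitz.

\begin{lemma}\label{admiss}
The function $f$ satisfies \eqref{class}. It has a minimizer in the unit ball,
and $f_*\le9/4$.
\end{lemma}

\begin{proof}
The first term of \eqref{gradh} is a $2K^2$-Lipschitz vector field. This is
because $x-\Pi_mx$ is $1$-Lipschitz in $x$ and $\chi'$ is $\frac12$-Lipschitz.
The second term is bounded by $32\sqrt m$. To differentiate $\nabla f$ twice
along a unit vector, move one derivative onto the Gaussian density for the first
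term, and both derivatives for the second. Since $\nabla^3f$ is symmetric, this
gives
\[
\|\nabla^3f\|\le\frac{2K^2}\sigma+\frac{32\sqrt{2m}}{\sigma^2}
\le\frac{48\sqrt m}{\sigma^2}\le\gamma .
\]
Here we used $K^2=1/(\sigma^2n')$, \eqref{facts} and \eqref{cond2}. Also
$\|\nabla f\|\le K\le\gamma\le G$.

At $p_m$ we have $N_m\le0$ and $W_m=1$. Therefore
$f(p_m)\le5/4+K\sigma\E\|\zeta\|\le9/4$. For $\|x\|\ge1$ we have
$f(x)\ge h(x)\ge K/2>9/4$, because $C_m$ lies in the ball of radius $1/2$.
\end{proof}

Given $j<m$ and a point $x$, let $r$ be the distance from $x$ to the span of
$v_1,\dots,v_j$. We call $x$ \emph{$j$-typical} if
\begin{equation}\label{typ}
|\ip x{v_i}|\le\kappa r,\qquad
|\ip x{v_{j+1}+\dots+v_i}|\le\kappa r\sqrt{i-j}\qquad\text{for all }j<i\le m .
\end{equation}
The wall at such a point does depend on the unknown vectors
$v_{j+1},\dots,v_m$. The next lemma shows that this dependence is very weak.

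\begin{lemma}\label{cone}
If $x$ is $j$-typical, then
$\|\Pi_mx-\Pi_jx\|^2\le d_j(x)^2-d_m(x)^2\le(\kappa'r)^2$.
\end{lemma}

\begin{proof}
The first inequality holds because $\Pi_jx\in C_m$. For the second, write
$\Pi_mx=\sum_ic_iv_i=c'+c''$, where $c'$ contains the terms with $i\le j$. Then
$c'\in C_j$. Put $c_{m+1}=0$. Summation by parts and \eqref{typ} give
\begin{align*}
\ip x{c''}&\le\kappa r\sum_{i>j}(c_i-c_{i+1})\sqrt{i-j}
=\kappa r\sum_{i>j}c_i\big(\sqrt{i-j}-\sqrt{i-j-1}\big)\\
&\le\kappa r\|c''\|\Big(\sum_{k=1}^m\frac1k\Big)^{1/2}\le\kappa'r\|c''\| .
\end{align*}
Consequently
\[
d_m(x)^2=\|x-c'\|^2-2\ip x{c''}+\|c''\|^2\ge d_j(x)^2-(\kappa'r)^2 .\qedhere
\]
\end{proof}

\begin{lemma}\label{close}
At almost every $j$-typical point $x$,
\[
h(x)\ge4,\qquad|h(x)-h_j(x)|\le\frac{\delta\|x\|}8,\qquad
\|\nabla h(x)-\nabla h_j(x)\|\le\frac{3\delta}4 .
\]
\end{lemma}

\begin{proof}
We have $d_j(x)\ge r$. By Lemma~\ref{cone}, the segment from $x-\Pi_jx$ to
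$x-\Pi_mx$ has length at most $\kappa'r$, so it stays at distance at least $r/2$
from the origin. The lemma and the bound on the Jacobian of $\Psi$ then give, at
$x$,
\begin{equation}\label{wall}
W_m\ge Kr/2,\qquad0\le W_j-W_m\le K\kappa'^2r,\qquad
\|\nabla W_j-\nabla W_m\|\le2K\kappa' .
\end{equation}

We next show that the pieces $\varphi_i$ with $i>j+1$ play no role. Suppose
first that $r\le80/K$. Then $32\sqrt m\,|\ip{v_i}x|<4/m$ for all $i>j$. So
$\varphi_i(x)<\varphi_{j+1}(x)$ for $i>j+1$, and $\varphi_{j+1}(x)\ge4$. Suppose
instead that $r>80/K$. Then $W_m(x)\ge40$, and for all $i>j$,
\[
\varphi_i(x)\le16+Kr/4<W_m(x)-1 .
\]
In both cases $h(x)\ge4$, and $h=\psi(N_{j+1},W_m)$ in a neighborhood of $x$.

The bound on the values now follows from \eqref{wall} and \eqref{facts}. For the
gradients we use \eqref{gradh}. If $\|x\|\ge1$, then
\[
W_j(x)\ge W_m(x)\ge K\|x\|/2>N_m(x)+1 .
\]
So $\chi'$ vanishes for both $h$ and $h_j$, and their gradients differ by at most
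$2K\kappa'$. If $\|x\|<1$, then $r<1$, and the two values of $\chi'$ differ by at
most $K\kappa'^2/2$. The gradients then differ by at most
$2K\kappa'+(K\kappa')^2\le3\delta/4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm3}]
Call $x$ \emph{$j$-good} if $x+\sigma\zeta$ is $j$-typical with probability at
least $1-1/n'$ over $\zeta$. For such $x$, let
$D=(\nabla h-\nabla h_j)(x+\sigma\zeta)$. Lemma~\ref{close} and \eqref{facts}
give
\[
\E\|D\|^2\le\frac{9\delta^2}{16}+\frac{4K^2}{n'}\le\delta^2 .
\]
It follows that
\begin{gather*}
\|\nabla f(x)-\nabla f_j(x)\|=\|\E D\|\le\delta,\\
\|\nabla^2f(x)-\nabla^2f_j(x)\|=\sigma^{-1}\|\E[D\zeta^\top]\|\le\delta/\sigma
\le\mu .
\end{gather*}
Both $h$ and $h_j$ lie between $0$ and $K(1+\|\cdot\|)$, and
$\E\|\sigma\zeta\|^2\le1$. Treating typical and atypical points separately, we
get
\[
|f(x)-f_j(x)|\le\frac\delta8(1+\|x\|)+\frac K{\sqrt{n'}}(2+\|x\|)
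\le\delta(1+\|x\|).
\]
Finally $f(x)\ge4(1-1/n')>f_*+1$ by Lemmas~\ref{admiss} and~\ref{close}.

We now define the oracle. In iteration $j+1$ it returns the value, gradient and
Hessian of $f_j$ if these satisfy Assumption~\ref{oracle} for $f$. Otherwise it
returns those of $f$. This oracle is admissible, and it returns the data of
$f_j$ at every $j$-good point.

Draw $v_1,\dots,v_m$ uniformly among orthonormal systems. We may assume that the
method makes exactly $m-1$ iterations. Consider the simulated run in which every
call of iteration $j+1$ is answered by $f_j$. The points of iteration $j+1$
depend only on the random seed and on $v_1,\dots,v_j$. The same is true of the
output, with $j=m-1$.

Let $x$ be one of these points, and condition on the seed, on $v_1,\dots,v_j$
and on $\zeta$. Each of the at most $2m$ conditions in \eqref{typ} for
$x+\sigma\zeta$ concerns a uniformly random unit vector in a space of dimension
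at least $n'/2$. By concentration on the sphere, each condition fails with
probability at most $2e^{-\Lambda^2/4}=2(3nQ)^{-4}$. By Markov's inequality, $x$
fails to be $j$-good with probability at most $4mn'(3nQ)^{-4}$.

There are at most $mQ$ such points, and $m\le n'\le n$. So all of them are good
with probability at least $1-4/81\ge19/20$. On this event the simulated run is
the actual run, and its output is not a $1$-solution. Averaging gives a fixed
system $v_1,\dots,v_m$ with the stated property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
In normalized units $\delta=\tau$ and $\mu=\tau\sqrt\gamma$. Then
$\sqrt\mu\le1+\gamma^{2/7}$. So \eqref{upper} follows from Theorem~\ref{thm1},
Theorem~\ref{thm2} and Lemma~\ref{sample}, by running whichever method has the
smaller bound.

For \eqref{lower}, take
$m=\lfloor c\min\{\gamma^{2/7},n^{2/3}\}/\Lambda^2\rfloor$, with $c>0$ small in
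terms of $\tau$. The first inequality of \eqref{cond2} holds, and it implies the
second. Since $\sqrt{1+\ln m}\le\Lambda$, condition \eqref{cond1} holds once $m$
exceeds a constant depending on $\tau$. Theorem~\ref{thm3} then gives
$T(Q)\ge m$. For smaller $m$, the right side of \eqref{lower} is negative if
$c_\tau$ is small enough.
\end{proof}

Three features of Theorem~\ref{thm3} are worth noting. First, the oracle is
fixed before the run. Its answer depends only on the query point and the
iteration number.

Second, the bound is not caused by the familiar term $\sqrt\mu$. A Hessian error
of order $\Lambda m^{3/2}$ is enough, and for it $\sqrt\mu$ is only about
$m^{3/4}$.

Third, the gradient error can be much smaller than $\epsilon/R$. Suppose that
$\delta R/\epsilon\ge n^{-1/4+c}$ for a fixed $c>0$, that $Q$ is polynomial, and
that \eqref{cond2} holds. Then about $(n\delta R/\epsilon)^{2/3}$ iterations are
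necessary, which is polynomially more than $\sqrt n$.

\section{Conclusion}

With inexact derivatives at the usual accuracy and polynomially many samples per
iteration, convex minimization with a Lipschitz Hessian takes
$\min\{(\gamma R^3/\epsilon)^{2/7},n^{2/3}\}$ iterations, up to logarithmic
factors. In the first regime, a Newton method that makes one call per iteration
is already optimal. In the second, learning a sampling covariance attains the
bound.

Our lower bound needs errors that vary between iterations, so it does not apply
to exact oracles. We have not determined the complexity when $\delta R/\epsilon$
is polynomially small. Nor have we optimized the batch size or the arithmetic
cost of Algorithm~\ref{alg2}.

\end{document}
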